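# Rounding corners and the remainder in the Weyl law for the volume spectrum of a surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume spectrum of a closed surface is the sequence $\omega_p$ of min-max values of length on $p$-parameter families of mod 2 cycles. It is known that $\omega_p$ is asymptotic to $\sqrt{\pi Ap}$, where $A$ is the area. We prove that the difference is bounded, for every smooth Riemannian or reversible Finsler metric. This order of the remainder is attained by the round sphere. The proof replaces cycles by a combinatorial chain complex, whose generators are labelings of the crossings of finitely many geodesics. Complexes belonging to different metrics are compared by a chain map which "rounds corners".

## 1 Introduction

### 1.1 Motivation

Let $M$ be a closed connected Riemannian surface, not necessarily orientable. Let $X(M)$ be the space of subsets of $M$ of finite perimeter, with the $L^1$ topology. Identifying each set with its complement gives the space of mod 2 boundaries. Let $\lambda$ be the mod 2 cohomology class of this double cover.

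A *$p$-sweepout* is a continuous map $\Phi$ from a finite complex to the space of boundaries, with $\Phi^*\lambda^p\ne0$ and with no concentration of mass. The last condition says that the length of $\Phi(t)$ in a ball of radius $r$ tends to zero uniformly as $r\to0$. The *$p$-width* is
$$\omega_p(M)=\inf_\Phi\,\sup_t\,\operatorname{length}(\Phi(t)).$$

The sequence of widths, called the *volume spectrum*, was studied by Gromov [8] and Guth [9] as a nonlinear analogue of the spectrum of the Laplacian. Gromov conjectured that it obeys a Weyl law. This was proved by Liokumovich, Marques and Neves [13], and the constant for surfaces was found by Chodosh and Mantoulidis [4]. If $M$ has area $A$, then
$$\omega_p(M)=\sqrt{\pi Ap}+o(\sqrt p).\tag{1}$$

The next problem is to find the true order of the remainder. For the Laplacian this is done by the theorem of Avakumović, Levitan and Hörmander. For the widths, the remainder can be read off in those examples where the whole spectrum has been computed: the round sphere [4], the round projective plane (Marx-Kuo [15]), and flat tori with their finite quotients (Sun [19]). We know of no published improvement on (1) for a general metric.

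### 1.2 The remainder term

Even for a Riemannian metric, our proof passes through Finsler metrics. In this paper a *Finsler metric* $F$ is always smooth, strongly convex and reversible. Its widths are defined by measuring length with $F$. Its *area* $A(M,F)$ is the Holmes–Thompson area, namely $1/\pi$ times the symplectic volume of the unit codisc bundle. This is the usual area when $F$ is Riemannian.

**Theorem 1.1.** *Let $F$ be a Riemannian or Finsler metric of area $A$ on a closed connected surface $M$. There is a constant $C=C(M,F)$ such that for all $p\ge1$,*
$$\left|\,\omega_p(M,F)-\sqrt{\pi Ap}\,\right|\le C.$$

The unit sphere has $\omega_p=2\pi\lfloor\sqrt p\rfloor$ by [4]. So the remainder need not converge, and its order in Theorem 1.1 is optimal.

A Weyl law for anisotropic integrands, with a constant defined as a limit, was recently proved by De Rosa and Halavati [6]. Theorem 1.1 also identifies that constant for Finsler surfaces. We use neither (1) nor any regularity theory for min-max cycles.

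### 1.3 Rounding corners

#### 1.3.1 The idea

Hutchings and Sullivan [12] describe the embedded contact homology of $T^3$ by means of convex lattice polygons. They order polygons by their positions relative to all lines, and they count dimensions by counting lattice points. Their basic move deletes a corner from the set of enclosed lattice points. It descends in the order and decreases length.

We use the counting idea. Counting the lattice points of nested polygons bounds the dimension of a family of short cycles on a flat torus. For other metrics, we work with the crossings of a finite system of geodesics, which we call *walls*, and with a move that resembles theirs.

#### 1.3.2 The generators and the move

A subset of the surface labels each crossing by $+$ or $-$. By Crofton's formula, its perimeter is approximated by a weighted count of sign changes along the walls. A third label $0$ marks a crossing whose sign is in transition.

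When the metric varies, the walls move, and from time to time one of them passes over a crossing of two others. This turns over a small triangle. If one corner of the triangle disagrees with the other two, we round it off:
$$(+,+,-)\longmapsto(+,+,+).$$
This rule extends to a chain map which does not increase the number of sign changes along any wall.

#### 1.3.3 Geometric interpretation

It follows that a small compactly supported perturbation of a flat metric affects the widths, up to bounded error, only through the way it scatters geodesics. Scattering is an area-preserving map of the space of lines. Perturbations placed one after another compose their scattering maps, while their effects on the widths add. Commutators therefore have no effect. By a theorem of Banyaga [2], only the Calabi invariant remains, and this measures the change in area.

To give meaning to "add", we work with filtered chain complexes under tensor product, and prove a cancellation law for them.

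#### 1.3.4 Earlier work

The use of commutators to bound a Weyl remainder is due to Edtmair [7], who treated symplectic Weyl laws, including the one for ECH capacities of smooth domains in $\mathbb R^4$. Wall systems were developed as discrete Finsler metrics by Cossarini [5]. Enveloping functions and the realization of scattering maps by Finsler metrics come from Burago and Ivanov [3].

Our treatment of flat tori is a chain-level version, for arbitrary norms, of Sun's argument [19], which uses lattice polygons, maps to circles and trigonometric polynomials. Polygons of this kind were attached to graphs on the torus by Schrijver [16]. Our equivalence relation on complexes is modeled on local equivalence in Floer theory [10, 18]. Section 4.3 takes the place of the interpolation theorems in [13, 14].

#### 1.3.5 The rest of the paper

Sections 2 and 3 are algebraic and combinatorial. Section 4 relates wall complexes to sets of finite perimeter. Section 5 treats flat tori and deformations of a disc. Theorem 1.1 is proved in Section 6, and Section 7 lists some questions that remain.

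#### 1.3.6 Index of frequently used notation

| Symbol | Meaning |
|---|---|
| $T,\ \varepsilon,\ \ell$ | involution, augmentation and level, §2.1 |
| $\preceq_c,\ \approx_c,\ w_p$ | comparison and widths of complexes, §2.1 |
| $S_a$ | staircase complex, §2.2 |
| $C(W)$ | complex of a wall system, §3.1 |
| $P(\alpha)$ | polygon of a labeling, §3.3 |
| $C(D,F),\ [D,F]$ | complex of a surface and its class, §4.1 |
| $F_b$ | metric of an enveloping function, §4.2 |
| $\operatorname{err}(D,F)$ | remainder class, §5.3 |

## 2 Filtered complexes

In this section we set up the algebra used to compare sequences of widths. All chain complexes are over $\mathbb Z/2$.

### 2.1 Morphisms and widths

**Definition 2.1.** A *filtered complex* is a nonnegatively graded chain complex $C$ with:

- a chain involution $T$ and a $T$-invariant augmentation $\varepsilon$;
- a homogeneous basis permuted by $T$;
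- a $T$-invariant *level* $\ell\ge0$ on the basis elements.

The level of a chain is the largest level of its terms, and we require that $\partial$ does not increase level. The complex is *free* if $T$ fixes no basis element. On a tensor product, $T$ acts diagonally and levels add.

A *morphism of loss $c$* is an equivariant chain map which preserves $\varepsilon$ and raises level by at most $c$. Write $C\preceq_cC'$ if every finite invariant subcomplex of $C$ has a morphism of loss $c$ to $C'$. Write $C\approx_cC'$ if this holds in both directions. We call $C$ and $C'$ *equivalent* if $C\approx_cC'$ for some $c$.

Losses add under composition and under tensor product. So the equivalence classes $[C]$ form a commutative semigroup, which we write additively.

Let $w_p(C)$ be the infimum of those $L$ for which there are chains $c_0,\dots,c_p$ of level at most $L$, with $\deg c_i=i$ and
$$\varepsilon(c_0)=1,\qquad \partial c_i=(1+T)c_{i-1}.\tag{2}$$

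**Lemma 2.2.**

(a) *If $C\preceq_cC'$, then $w_p(C')\le w_p(C)+c$.*

(b) $w_p(C)\le w_p(C\otimes C')\le w_p(C)+w_p(C')$.

*Proof.* Morphisms preserve (2). This gives (a), and, using the morphism $1\otimes\varepsilon$, the first half of (b). If $c_i$ and $c_i'$ satisfy (2), then so do the chains $d_j=\sum_ic_i\otimes T^ic'_{j-i}$. ∎

### 2.2 Cancelling staircases

Let $s(0)=0,s(1),s(2),\dots$ be a nondecreasing concave sequence. The *staircase* $S(s)$ has basis elements $e_i,Te_i$ of degree $i$ and level $s(i)$, with $\varepsilon(e_0)=1$ and $\partial e_i=(1+T)e_{i-1}$. It is the cellular complex of $S^\infty$. Equation (2) forces $c_i\in\{e_i,Te_i\}$, so $w_p(S(s))=s(p)$. We write $S_a$ for the staircase with $s(i)=\sqrt{ai}$.

**Proposition 2.3.** *If $C$ is free and $C\otimes S_a\preceq_cC'\otimes S_a$, then $C\preceq_{c+1}C'$.*

*Proof.* We remove the steps of the staircase one at a time.

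**Step 1.** Given $s$, put $s'(i)=s(i+1)-s(1)$. Let $J$ be the complex of an interval with its reflection. It has basis elements $u,Tu$ of degree 0 and level 0, and $y=Ty$ of degree 1 and level $s(1)$, with $\partial y=u+Tu$.

We have $S(s)\approx_0J\otimes S(s')$. A morphism in one direction is given by
$$e_i\mapsto u\otimes e_i+y\otimes Te_{i-1},\qquad e_{-1}=0.$$
It has loss 0 because $s'\le s$ by concavity. A morphism in the other direction is given by
$$u\otimes z\mapsto\varepsilon(z)e_0,\qquad y\otimes e_i\mapsto e_{i+1}.$$

**Step 2.** We cancel $J$. Given a morphism $f\colon Y\otimes J\to Y'\otimes J$, take its partial trace
$$\hat f(z)=\sum_{\beta\in\{u,Tu,y\}}(1\otimes\beta^*)f(z\otimes\beta).$$
This is an equivariant chain map, since the evaluation and coevaluation maps of $J$ are. Its loss is at most that of $f$.

If $\deg z=0$, then $\varepsilon\hat f(z)$ is the trace of the chain map $\beta\mapsto(\varepsilon\otimes1)f(z\otimes\beta)$ of $J$. That map acts on $H_*(J)=\mathbb Z/2$ by $\varepsilon(z)$. By the Hopf trace formula, $\varepsilon\hat f(z)=\varepsilon(z)$. Thus $\hat f$ is a morphism.

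**Step 3.** Applying Steps 1 and 2 a total of $m$ times gives
$$C\otimes S(s_m)\preceq_cC'\otimes S(s_m)\preceq_0C',\qquad s_m(i)=\sqrt{a(m+i)}-\sqrt{am}.$$
Let $C^L$ be the part of $C$ of level at most $L$. The map $1\otimes\varepsilon\colon C^L\otimes S(s_m)\to C^L$ is surjective with acyclic kernel. Since $C$ is free, induction on degree gives an equivariant chain section which takes $C^L$ into $C^L\otimes S(s_m)$ for every $L$. In degrees at most $N$ its loss is at most $s_m(N)$, and this tends to zero as $m\to\infty$. ∎

## 3 Wall complexes

We now define the combinatorial complexes and prove the two facts about them that we need.

### 3.1 The generators

A *wall system* $W$ on a compact surface is a finite collection of properly embedded arcs and circles, each with a positive weight. The walls are pairwise transverse, with no triple points and no crossings on the boundary. Let $V$ be the set of crossings.

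**Definition 3.1.** The complex $C(W)$ is generated by the labelings $\alpha\colon V\to\{+,0,-\}$.

- The degree of $\alpha$ is its number of zeros, and $\partial\alpha$ is the sum of all ways to replace one zero by a sign.
- $T\alpha=-\alpha$, and $\varepsilon(\alpha)=1$ in degree zero.
- For a wall $\gamma$, let $v_\gamma(\alpha)$ be the largest number of sign changes along $\gamma$ that can be obtained by replacing its zeros with signs. The level $\ell(\alpha)$ is the weighted sum of the $v_\gamma(\alpha)$.

So $C(W)$ is the cellular complex of the cube $[-1,1]^V$. Note that the maximum defining $v_\gamma$ is taken separately for each wall. If $\alpha'$ is a vertex of the cell $\alpha$, then
$$\ell(\alpha')\le\ell(\alpha)\le\ell(\alpha')+4\deg(\alpha)\cdot(\text{largest weight}).\tag{3}$$

### 3.2 Rounding corners of triangles

A *triangle move* slides one wall over the crossing of two others. Three crossings are involved. Each of the three walls contains two of them consecutively, and the move reverses their order.

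**Proposition 3.2.** *If $W'$ is obtained from $W$ by a triangle move, there is a morphism $C(W)\to C(W')$ of loss zero.*

*Proof.* Keep the labels of all crossings other than the three involved. On those three, define
$$\begin{aligned}
R(+,+,+)=R(+,+,-)&=(+,+,+),\\
R(+,+,0)&=0,\\
R(+,0,-)&=(0,+,+)+(-,0,+)+(-,-,0),\\
R(+,0,0)&=(-,0,0),\\
R(0,0,0)&=(0,0,0).
\end{aligned}$$
Extend $R$ so that it commutes with $T$ and with permutations of the crossings. The third line is consistent with this, since both sides are fixed by $T$ composed with the exchange of the first and third crossings.

We check that $R$ is a chain map. Both $\partial R$ and $R\partial$ vanish on $(+,+,0)$, and both send $(+,0,-)$ to $(+,+,+)+(-,-,-)$. Next,
$$R\partial(+,0,0)=R(+,0,-)+R(+,-,0)=\partial(-,0,0),$$
because the two copies of $(0,+,+)$ cancel. Finally, $R$ permutes the six faces of the cube.

To compare levels, read the two labels on one of the walls, before and after the move, remembering that the two crossings change places. Up to an overall sign, there are three cases.

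- The old pair is $(+,+)$. Then so is the new pair.
- The old pair is $(+,-)$, $(+,0)$ or $(0,-)$. Then the new pair is one of
$$(+,+),\quad(+,0),\quad(+,-),\quad(0,-),\quad(-,-).$$
The old pair can be completed to $(+,-)$. Each completion of the new pair is $(+,+)$, $(+,-)$ or $(-,-)$. Substituting one of these for $(+,-)$ in a sequence never adds sign changes.
- The old pair is $(0,0)$. Then every completion was already available.

Thus no $v_\gamma$ increases. ∎

### 3.3 Lattice polygons

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. Fix pairwise independent primitive vectors $m_1,\dots,m_k\in\mathbb Z^2$, with $k\ge2$, and numbers $c_j>0$. These define a norm
$$F(v)=\sum_jc_j\,|\det(v,m_j)|.\tag{4}$$
Let $W_n$ consist of $n$ equally spaced closed lines in each class $m_j$, each of weight $c_j/n$, placed so that there are no triple points. Write $\operatorname{per}_F$ for the $F$-perimeter of a convex set. Polygons are allowed to be segments or points.

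**Proposition 3.3.** *Let $N<n$. Each generator $\alpha$ of $C(W_n)$ of degree at most $N$ determines a centrally symmetric convex lattice polygon $P(\alpha)$, with the following properties.*

(a) $(1-N/n)\operatorname{per}_F(P(\alpha))\le2\ell(\alpha)$.

(b) *In degrees at most $N$, there is an equivariant augmented chain map from $C(W_n)$ to the cellular complex of $S^\infty$ which takes $\alpha$ into the sphere of dimension $\#(P(\alpha)\cap\mathbb Z^2)$.*

*Proof.* **Step 1.** Regard $W_n$ as a graph. If $c$ is an edge path avoiding the zeros of $\alpha$, let $s(c)$ be the number of sign changes along it. Define
$$P(\alpha)=\{z\in\mathbb R^2:\ 2\det(z,[c])\le s(c)\text{ for all such closed paths }c\}.$$
It suffices to use simple closed paths, so there are finitely many inequalities. The set is symmetric and contains the origin. We have $P(-\alpha)=P(\alpha)$, and $P(\alpha')\subset P(\alpha)$ when $\alpha'$ is a face of $\alpha$.

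Put $h_j=\max_{z\in P(\alpha)}\det(z,m_j)$. At least $n-N$ walls in the class $m_j$ contain no zero, and each has at least $2h_j$ sign changes. So $P(\alpha)$ is bounded. Since $\operatorname{per}_F(P(\alpha))=4\sum c_jh_j$, we obtain (a).

**Step 2.** We show that a corner $z$ of $P(\alpha)$ is a lattice point, and attach a phase to it.

Call a closed path *tight* if it is homologically nontrivial and its inequality is an equality at $z$. Let $G(\alpha)$ be the union of the tight paths. As $z$ is a corner, two tight paths have independent homology classes. These two meet each other, and every tight path meets one of them. So $G(\alpha)$ is connected, its complementary regions are discs, and its preimage in $\mathbb R^2$ is connected.

Give an oriented edge $e$ avoiding the zeros the cost $s(e)-2\det(z,\vec e\,)$, where $\vec e$ is its displacement vector. No closed path has negative cost. Let $\phi(v)$ be the least cost of a path ending at $v$. The increment of $\phi$ along an edge is at most the cost of that edge, so along a tight path it equals the cost. Hence
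$$\alpha(v)\,e^{-\pi i\phi(v)}\,e^{-2\pi i\det(z,v)}$$
is constant on the vertices of the preimage of $G(\alpha)$. Translating $v$ by $\mathbb Z^2$ shows that $z\in\mathbb Z^2$.

Add a constant to $\phi$ so that the displayed expression equals 1. The resulting function $\phi_\alpha$ on the vertices of $G(\alpha)$ is determined up to an even integer. We have $\phi_{-\alpha}=\phi_\alpha+1$. If $\alpha'$ is a face of $\alpha$ with the same polygon, then $G(\alpha)\subset G(\alpha')$, and $\phi_{\alpha'}$ restricts to $\phi_\alpha$.

**Step 3.** Choose one corner of each polygon, once and for all. A simplex of the barycentric subdivision of the $N$-skeleton of the cube is a chain of cells $\alpha_0<\dots<\alpha_r$. If these all have the same polygon, send the point with barycentric coordinates $t_i$ to
$$\sum_it_i\cdot\big(\text{mean of }\phi_{\alpha_0}\text{ over the vertices of }G(\alpha_i)\big)\ \in\ \mathbb R/2\mathbb Z.$$
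By Step 2 this is compatible with faces, and it carries $T$ to the antipodal map. If the polygon has $2j+1$ lattice points, regard the target as circle number $j$ in the join $S^\infty=S^1*S^1*\cdots$, counting from zero.

On a general simplex the polygons are nested. Nested lattice polygons with equally many lattice points coincide. So the simplex is a join of simplices of the previous kind which map to distinct circles, and we take the join of those maps.

The result is equivariant. It takes a cell whose polygon has $2j+1$ lattice points into $S^{2j+1}$. Equivariant cellular approximation preserves this property and gives (b). ∎

## 4 Sets of finite perimeter

In this section we attach a filtered complex to a surface. We show that it computes the widths, that it is additive under cutting, and that wall complexes approximate it.

### 4.1 The complex of a surface

Let $D$ be a compact surface with piecewise smooth Lipschitz boundary, possibly empty. Let $F$ be a continuous field of norms on $D$. For $\Omega\in X(D)$, let $\operatorname{Per}(\Omega)$ be the $F$-length of the reduced boundary of $\Omega$ in the interior of $D$.

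We use the following standard facts [1]. The function $\operatorname{Per}$ is lower semicontinuous in $L^1$, and its sublevel sets $X^L=\{\operatorname{Per}\le L\}$ are compact. Every set can be approximated, in $L^1$ and in perimeter, by smooth sets. Finally,
$$\operatorname{Per}(\Omega\cup\Omega')+\operatorname{Per}(\Omega\cap\Omega')\le\operatorname{Per}(\Omega)+\operatorname{Per}(\Omega'),\tag{5}$$
with equality if the two reduced boundaries meet in a set of length zero.

**Definition 4.1.** The complex $C(D,F)$ is spanned by the singular simplices in $X(D)$ on which $\operatorname{Per}$ is bounded. The level of a simplex is the supremum of $\operatorname{Per}$ on it, and $T$ takes complements. This is a free filtered complex, and we denote its class by $[D,F]$.

We identify $\Omega$ with $2\chi_\Omega-1$, so that $X(D)$ lies in $\mathcal E=L^1(D;[-1,1])$.

### 4.2 Grids

Fix a smooth strongly convex norm $F_0$ on $\mathbb R^2$ and a closed round disc $B$. From now on, "close" and "small" refer to the $C^\infty$ topology when applied to functions, metrics and diffeomorphisms. The thresholds may depend on $F_0$ and on the discs being used.

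Parametrize the dual unit circle of $F_0$ counterclockwise by $\xi(\theta)$, with $\xi(\theta+\pi)=-\xi(\theta)$. Put $b_0(x,\theta)=\langle\xi(\theta),x\rangle$.

**Definition 4.2.** An *enveloping function* is a smooth function $b$ on $B\times\mathbb R/2\pi\mathbb Z$ which is close to $b_0$ and satisfies $b(x,\theta+\pi)=-b(x,\theta)$.

The curve $\theta\mapsto d_xb(x,\theta)$ is then the unit cosphere of a Finsler metric $F_b$. Put $f_\theta=\partial_\theta b(\cdot,\theta)$. The function $\theta\mapsto d_xb(v)$ rises once from $-F_b(v)$ to $F_b(v)$ and falls once. This gives the Crofton formula
$$F_b(v)=\frac12\int_0^\pi|df_\theta(v)|\,d\theta.\tag{6}$$
By strict convexity, $df_\theta$ and $df_{\theta'}$ are independent unless $\theta\equiv\theta'$ mod $\pi$. Since $b$ is close to $b_0$, the level sets of $f_\theta$ in $B$ are connected, and two distinct points lie on the same level set for only finitely many $\theta$.

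We consider norms $F=\sum_{j=1}^kc_j|df_j|$, with $k\ge2$, in two cases:

- $D=\mathbb T$ and $f_j=\det(\cdot,m_j)$ mod 1, as in (4);
- $D=B$ and $f_j=f_{\theta_j}$, for distinct $\theta_j\in[0,\pi)$.

The *grid* $W_n$ consists of the level sets of the $f_j$ at spacing $1/n$, with generic offsets and weights $c_j/n$. We embed its cube in $\mathcal E$ by extending functions from each crossing over its Voronoi cell. Labelings without zeros thus become subsets of $D$. On these, $\ell$ is a weighted count of cut edges, so it satisfies the inequality (5).

**Lemma 4.3.**

(a) *If $\alpha_n$ are labelings of $W_n$ without zeros and $\ell(\alpha_n)$ is bounded, then a subsequence converges in $L^1$ to a set. If $\alpha_n\to\Omega$, then $\operatorname{Per}(\Omega)\le\liminf\ell(\alpha_n)$.*

(b) *Every $\Omega\in X(D)$ is the limit of such a sequence with $\ell(\alpha_n)\to\operatorname{Per}(\Omega)$.*

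*Proof.* (a) It suffices to work on compact subsets of the interior. There the crossings are $O(1/n)$-dense, and a ball of radius $O(1/n)$ contains boundedly many of them. Any two crossings in such a ball are joined by boundedly many edges. Only $O(n)$ edges are cut. So the sets $\alpha_n$ have locally bounded perimeter, which gives compactness. Moreover, outside a set of area $O(1/n)$, all crossings within distance $O(1/n)$ of a given point have the same sign.

Fix $j$, and use local coordinates $(f_j,f_i)$ with $i\ne j$. The labels define a step function on each wall of the $j$th family. Extend it, independently of $f_j$, as far as the next wall. By the previous paragraph, the functions so obtained also converge to $\Omega$.

Count their sign changes along the level sets of $f_j$, and integrate with respect to $c_j\,df_j$. The result is the contribution of the $j$th family to $\ell(\alpha_n)$. By lower semicontinuity of directional variation, its lower limit is at least the integral of $c_j|df_j|$ over the reduced boundary of $\Omega$. Now sum over $j$.

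(b) By a diagonal argument, we may assume that $\partial\Omega$ is smooth and that each $f_j$ has finitely many critical points on it. Label a crossing $+$ if it lies in $\Omega$. The number of sign changes on a wall is at most its number of intersections with $\partial\Omega$. The weighted sum of these intersection numbers tends to $\operatorname{Per}(\Omega)$. ∎

### 4.3 Approximation

Let $Y_n$ denote either the sequence $C(W_n)$ for a grid, or the constant sequence $C(D,F)$ for arbitrary $(D,F)$. In both cases chains have supports in $\mathcal E$, and the conclusions of Lemma 4.3 hold for the generators of degree zero.

**Lemma 4.4.** *Given $\Omega_*\in X(D)$, $N$, and $\kappa,\eta>0$, there is $\eta'>0$ with the following property for large $n$. Every reduced cycle in $Y_n$ of degree at most $N$, supported within $\eta'$ of $\Omega_*$, bounds a chain supported within $\eta$ of $\Omega_*$ whose level is larger by at most $\kappa$.*

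*Proof.* **Step 1.** We choose an increasing continuous family of sets $\Sigma_s$ running from $\emptyset$ to $D$. We want $\operatorname{Per}(\Sigma_s)$ to be continuous in $s$, and every $\partial\Sigma_s$ to meet the reduced boundary of $\Omega_*$ in length zero. Take $\Sigma_s=\{h<s\}$, with $h$ as follows.

- For the constant sequence, $h$ is a generic height function for an embedding of $D$ in Euclidean space. In particular it is Morse.
- For a grid on $B$, $h=f_\theta$ with $\theta$ generic.
- For a grid on $\mathbb T$, $h$ is a generic linear function on a generically placed fundamental square.

In each case two distinct points are separated by almost every $h$. By Fubini's theorem, for any finite measure without atoms, almost every $h$ has all its level sets null. Applying this to length on $\partial D$ and on the reduced boundary of $\Omega_*$ gives both properties.

For a grid, order the crossings by the value of $h$, and use the initial segments in place of the sets $\Sigma_s$. The boundary of $\Sigma_s$ consists of boundedly many arcs, on each of which every $f_j$ is monotone. So an initial segment ending at the value $s$ has level at most $\operatorname{Per}(\Sigma_s)+O(1/n)$.

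**Step 2.** Let $\Omega_n\to\Omega_*$ be given by Lemma 4.3(b); for the constant sequence take $\Omega_n=\Omega_*$. Deform a set $\Omega$ to $\Omega\cup\Omega_n$ through the sets $\Omega\cup(\Omega_n\cap\Sigma_s)$. Two applications of (5) bound the increase in level by
$$\ell(\Omega_n)+\ell(\Sigma_s)-\ell(\Omega_n\cup\Sigma_s)-\ell(\Omega\cap\Omega_n\cap\Sigma_s).$$
As $n\to\infty$, $\Omega\to\Omega_*$ and $s\to s_0$, the upper limit of this expression is at most
$$\operatorname{Per}(\Omega_*)+\operatorname{Per}(\Sigma_{s_0})-\operatorname{Per}(\Omega_*\cup\Sigma_{s_0})-\operatorname{Per}(\Omega_*\cap\Sigma_{s_0})=0.$$
So the increase is less than $\kappa/3$ for all $s$, provided $n$ is large and $\Omega$ is near $\Omega_*$.

The same deformation, applied to complements, carries $\Omega\cup\Omega_n$ to $\Omega_n$. The distance to $\Omega_n$ never increases in either stage.

For the constant sequence this is a contraction of $X(D)$, and the associated chain homotopy fills the cycle. For a grid it is a succession of maps, each of which sets one coordinate of the cube to a fixed sign. Sliding that coordinate gives a cellular chain homotopy. The cells involved have dimension at most $N+1$, so their diameters in $\mathcal E$ tend to zero. By (3), their levels are within $O(N/n)$ of the levels of their vertices. ∎

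**Lemma 4.5.** *Given a finite set $\Lambda$ of levels, $N$, and $\kappa>0$, there is $\eta>0$ with the following property. Let $Z$ be a finite invariant complex of singular simplices of dimension at most $N$ in the $\eta$-neighborhood of $X^{\max\Lambda}$ in $\mathcal E$. For large $n$ there is an equivariant augmented chain map $Z\to Y_n$ which, for each $L\in\Lambda$, takes simplices in the $\eta$-neighborhood of $X^L$ to chains of level at most $L+\kappa$.*

*Proof.* Since $X^{\max\Lambda}$ is compact, the constants in Lemma 4.4 can be chosen uniformly for $\Omega_*$ in this set. Apply that lemma $N$ times, with error $\kappa/(N+1)$. This gives scales $\eta_N\gg\dots\gg\eta_0$ such that cycles within $3\eta_i$ of such an $\Omega_*$ can be filled within $\eta_{i+1}$ of it. Take $\eta\ll\eta_0$.

Subdivide $Z$ barycentrically until its simplices have diameter less than $\eta$. For a simplex $\tau$, let $L(\tau)$ be the least $L\in\Lambda$ such that $\tau$ lies in the $\eta$-neighborhood of $X^L$. This does not increase on passing to a face.

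Using Lemma 4.3(b), send each vertex $\tau$ to a generator within $2\eta$ of it, of level at most $L(\tau)+\kappa/(N+1)$. Extend over the higher simplices by induction, using Lemma 4.4. The involution acts freely on simplices, so we can make these choices equivariantly. ∎

### 4.4 Widths, cutting, and comparison with grids

**Proposition 4.6.**

(a) *If $M$ is closed and connected, then $w_p(C(M,F))=\omega_p(M,F)$.*

(b) *If $D$ is cut along piecewise smooth curves into surfaces $D_1,\dots,D_r$ as in §4.1, then $[D,F]=\sum_i[D_i,F]$.*

(c) *Let $W_n$ be a grid for $(D,F)$, and let $\kappa>0$. Any finite invariant subcomplex of $C(D,F)$ has a morphism of loss $\kappa$ to $C(W_n)$ for large $n$. Given $N$ and $L$, the part of $C(W_n)$ of degree at most $N$ and level at most $L$ has a morphism of loss $\kappa$ to $C(D,F)$ for large $n$.*

*Proof.* Whenever we use Lemma 4.5, we take $\Lambda$ to be finely spaced over the relevant range of levels.

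(a) By the transfer exact sequence, a double cover has $\lambda^p\ne0$ exactly when its total space carries chains satisfying (2). So a sweepout yields such chains, and $w_p\le\omega_p$.

Conversely, apply Lemma 4.5, for the constant sequence, to chains satisfying (2). The resulting simplices form a finite complex with a free involution, and $\lambda^p\neq0$ on its quotient. By the proof of Lemma 4.4, each set that occurs is a Boolean combination of boundedly many sets. Each of these belongs to a fixed finite list, or is a sublevel set of one of finitely many Morse functions. So there is no concentration of mass, and we have a $p$-sweepout.

(b) We have $X(D)=\prod X(D_i)$. The perimeter in $D$ exceeds the sum of the perimeters in the $D_i$ by an amount between zero and the length of the cuts. The Eilenberg–Zilber map is therefore a morphism $\bigotimes C(D_i,F)\to C(D,F)$, with loss at most that length.

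In the other direction, subdivide a finite subcomplex of $C(D,F)$ into simplices of diameter less than $\eta$. The projections of a simplex of level $L$ lie in the $\eta$-neighborhoods of sublevel sets $X^{L_i}\subset X(D_i)$, with $\sum L_i\le L$. Apply the Alexander–Whitney map, and then Lemma 4.5 in each factor. Subdivision and the Eilenberg–Zilber and Alexander–Whitney maps are natural, hence equivariant.

(c) The first assertion is Lemma 4.5. For the second, barycentric subdivision turns the cells of the cube into singular chains in $\mathcal E$. By Lemma 4.3(a), when $n$ is large, each cell of degree at most $N$ and level at most $L'\in\Lambda$ lies within $\eta$ of $X^{L'}$. Now apply Lemma 4.5 for the constant sequence. ∎

## 5 Flat tori and deformations

We now transfer the results of Section 3 to surfaces, and deduce a cancellation law.

### 5.1 The example of a flat torus

**Proposition 5.1.** *If $F$ is a constant norm on $\mathbb T$, then $[\mathbb T,F]=[S_a]$ with $a=\pi A(\mathbb T,F)$.*

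By a linear change of coordinates, the same holds for any lattice.

*Proof.* Let $Q=\{z:\det(z,v)\le F(v)\text{ for all }v\}$. This is the dual unit ball turned by a right angle, so it has area $a$. The $F$-perimeter of a convex set $P$ is twice the mixed area of $P$ and $Q$. By Minkowski's inequality,
$$\operatorname{per}_F(Q)=2a,\qquad\operatorname{per}_F(P)\ge2\sqrt{a\cdot\operatorname{area}(P)}.\tag{7}$$
Also, $F$ can be approximated by norms of the form (4), because $Q$ can be approximated by symmetric polygons with rational edge directions. Below, $C_1$ and $C_2$ depend only on $F$.

We first map $S_a$ to $C(\mathbb T,F)$. Let $u\ne0$ be a real linear combination of the functions $e^{2\pi i\det(z,\cdot)}$ with $z\in rQ\cap\mathbb Z^2$. On a closed line of primitive class $m$, either $u$ vanishes identically or it has at most $2\max_{z\in rQ}\det(z,m)$ zeros. Integrating over lines gives
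$$\operatorname{Per}(\{u>0\})\le\tfrac12\operatorname{per}_F(rQ)=ar,$$
where the inequality is obtained first for norms of the form (4), and then for $F$ by approximation.

These nested spaces of functions have dimension $ar^2+O(r)$. So $u\mapsto\{u>0\}$ gives an equivariant map $S^\infty\to X(\mathbb T)$, on whose $i$-skeleton the perimeter is at most $\sqrt{ai}+C_1$. The map is continuous because the zero set of $u$ has area zero. Thus $S_a\preceq_{C_1}C(\mathbb T,F)$.

Conversely, take a finite subcomplex of $C(\mathbb T,F)$. Approximate $F$ by a norm (4), and use Proposition 4.6(c) to map the subcomplex to $C(W_n)$, with $n$ large. The loss so far is arbitrarily small. Then apply Proposition 3.3. By Pick's formula and (7), every convex lattice polygon $P$ satisfies
$$\sqrt{a\cdot\#(P\cap\mathbb Z^2)}\le\tfrac12\operatorname{per}_F(P)+C_2.$$
The composition is therefore a morphism to $S_a$ of loss at most $C_2+1$. ∎

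Two rectangular Euclidean tori of the same height can be cut into cylinders and reassembled into a single torus. By Proposition 4.6(b),
$$[S_a]+[S_{a'}]=[S_{a+a'}].\tag{8}$$

### 5.2 Deforming an enveloping function

**Proposition 5.2.** *If two enveloping functions $b$ and $b'$ agree near $\partial B$, then*
$$[B,F_b]=[B,F_{b'}],\qquad A(B,F_b)=A(B,F_{b'}).$$

*Proof.* We have $\pi A(B,F_b)=\frac12\int_0^{2\pi}\big(\int_Bd_xb\wedge df_\theta\big)\,d\theta$. So the areas agree by Stokes' theorem.

Fix a finite subcomplex of $C(B,F_b)$. Replace the integral (6), for both metrics, by the same fine Riemann sum. This changes levels by a factor arbitrarily close to 1. Form the grids of the enveloping functions $(1-t)b+tb'$, using the same spacing and offsets for all $t\in[0,1]$.

As $t$ varies, the walls stay fixed near $\partial B$. Walls of one family stay disjoint, and walls of different families stay transverse. After a small perturbation of this motion for $0<t<1$, the wall system changes only by isotopies and finitely many triangle moves.

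Take $n$ large, and map the subcomplex to the initial grid by Proposition 4.6(c). Apply Proposition 3.2 at each triangle move. This preserves degree and has loss zero, however many moves there are. Finally, return to $C(B,F_{b'})$ by Proposition 4.6(c). The total loss is arbitrarily small, and the argument is symmetric in $b$ and $b'$. ∎

Any Finsler metric $F$ which is close to $F_0$ on a somewhat larger disc has an enveloping function on $B$. Indeed, let $b(\cdot,\theta)$ solve the eikonal equation $F^*(d_xb)=1$, with $b=0$ on the line $\ker\xi(\theta)$ and $d_xb$ near $\xi(\theta)$. The method of characteristics shows that $b$ exists and is close to $b_0$. It is odd by reversibility and uniqueness.

### 5.3 The remainder class

**Proposition 5.3.** *The semigroup generated by the classes of compact Finsler surfaces $(D,F)$ is cancellative.*

*Proof.* By Proposition 2.3 and (8), it suffices to show that each $[D,F]$ is a summand of some $[S_a]$. By Proposition 4.6(b), we may suppose that $D$ is a small triangle.

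After dilating the coordinates and the metric, $D$ lies in the unit disc, and $F$ is close to a constant norm $F_0$ on a much larger disc. Let $b$ be an enveloping function for $F$ on the disc $B$ of radius 2. Choose a cutoff $\zeta$ which is 1 on the unit disc and 0 near $\partial B$, and put $b'=b_0+\zeta(b-b_0)$.

Extend $F_{b'}$ by $F_0$ to the torus $\mathbb R^2/(10\mathbb Z)^2$. This torus contains $(D,F)$. By Propositions 5.2 and 4.6(b) it has the same class as the flat torus, which is a staircase by Proposition 5.1. Cutting out $D$ and undoing the dilation completes the proof. ∎

The semigroup therefore embeds in its group of differences $\Gamma$. By (8), there is a homomorphism $\sigma\colon\mathbb R\to\Gamma$ with $\sigma(a)=[S_a]$ for $a>0$.

**Definition 5.4.** The *remainder class* is
$$\operatorname{err}(D,F)=[D,F]-\sigma\big(\pi A(D,F)\big)\in\Gamma.$$

It is additive under cutting, and it vanishes for flat tori.

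## 6 Proof of the main theorem

We show that the remainder class of a closed surface does not depend on the metric. Comparing a metric with its rescalings then proves Theorem 1.1.

### 6.1 Scattering

Let $F$ be a small perturbation of a constant norm $F_0$, supported in the interior of a fixed large disc $B$. Put
$$\Delta(F)=\operatorname{err}(B,F)-\operatorname{err}(B,F_0).$$
By additivity, $\Delta(F)$ is unchanged if we enlarge $B$ or translate the perturbation. It is also additive for perturbations whose supports are separated by a line.

A geodesic of $F$ arrives along one oriented line and leaves along another. This defines the *scattering map* of $F$.

**Lemma 6.1.** *If two such perturbations $F$ and $F'$ have the same scattering map, then $\Delta(F)=\Delta(F')$.*

*Proof.* Let $B'$ be a slightly smaller disc whose interior contains both supports. Corresponding geodesics enter and leave $B'$ at the same points and in the same directions. By the first variation formula, the difference of their lengths in $B'$ is locally constant on the connected space of lines meeting the interior of $B'$. It vanishes for lines that miss the supports, so it vanishes identically.

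Take an enveloping function $b$ for $F$, defined on a disc much larger than $B$. For each $\theta$, let $b'(\cdot,\theta)$ solve the eikonal equation for $F'$, with the same Cauchy data as $b(\cdot,\theta)$ on a transversal upstream of $B$. Its characteristics leave $B'$ along the same lines as those of $b$, after the same length. So $b'=b$ outside $B'$.

The function $-b'(\cdot,\theta+\pi)$ solves the same equation and also agrees with $b(\cdot,\theta)$ outside $B'$. By uniqueness, $b'$ is odd. Now apply Proposition 5.2. ∎

### 6.2 Commutators

We recall some facts about the group $\mathcal G$ of compactly supported area-preserving diffeomorphisms of an open rectangle $U$.

- Every element is the time-one map of a compactly supported Hamiltonian $K_t$, and any two such isotopies with the same endpoint are homotopic. This is Smale's theorem [17] combined with Moser's argument.
- An element close to the identity is generated by a small Hamiltonian, as one sees from its generating function.
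- The Calabi invariant $\operatorname{Cal}=\int\!\!\int_UK_t\,dt$ is a surjective homomorphism $\mathcal G\to\mathbb R$. Its kernel is perfect, by Banyaga's theorem [2].

**Proposition 6.2.** *If $F$ is a sufficiently small perturbation of $F_0$, supported in the disc of radius 3, then $\Delta(F)=0$.*

*Proof.* **Step 1.** We begin with perturbations which leave the nearly vertical directions unchanged. Use coordinates $(x,y)$, and let $\mu$ be the momentum conjugate to $y$. The unit covectors of $F_0$ belonging to rightward directions form an arc
$$\{(-H_0(\mu),\mu):\mu\in I\},$$
where $I$ is an open interval and $H_0''>0$.

Let $K(x,y,\mu)$ be small and supported in a fixed compact subset of $\mathbb R^2\times I$. Replace $H_0$ by $H_0+K$, and change the opposite arc symmetrically. This defines a Finsler metric $F_K$, and every perturbation of the kind under consideration arises in this way. The rightward geodesics of $F_K$ obey Hamilton's equations for $H_0+K$, with $x$ as time.

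Parametrize rightward lines by $(q,\mu)$, where $q$ is the height at $x=0$. On these lines, the scattering map $\varphi$ of $F_K$ is generated by the Hamiltonian
$$K\big(x,\ q+xH_0'(\mu),\ \mu\big).$$
In particular $\operatorname{Cal}(\varphi)=\int K\,dx\,dy\,d\mu$. By reversibility, $\varphi$ determines the whole scattering map.

Fix a large rectangle $U$ with compact closure in $\mathbb R\times I$. Each $\varphi\in\mathcal G$ close to the identity arises from a small $K$, which can be supported over any given interval of the $x$-axis. By Lemma 6.1, $e(\varphi)=\Delta(F_K)$ is well defined. Placing two perturbations in successive vertical strips shows that, near the identity,
$$e(\varphi\psi)=e(\varphi)+e(\psi).\tag{9}$$

For any isotopy $\varphi_t$ in $\mathcal G$ starting at the identity, form the sum $\sum_ie(\varphi_{t_i}\varphi_{t_{i-1}}^{-1})$ over a fine partition. By (9), the sum is unchanged by refinement. It is also unchanged by homotopy with fixed ends, as one sees by dividing the homotopy into small squares. It is additive under concatenation. Thus $e$ extends to a homomorphism $\mathcal G\to\Gamma$.

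Since $\Gamma$ is abelian, Banyaga's theorem gives an additive map $\chi\colon\mathbb R\to\Gamma$ such that
$$\Delta(F_K)=\chi\Big(\int K\Big).\tag{10}$$

**Step 2.** We show that $\chi=0$. Choose a bump function $\beta(\mu)$ with positive integral. On the torus $\mathbb R^2/(10\mathbb Z)^2$, choose a partition of unity $\zeta_1,\dots,\zeta_r$ supported in unit discs. For small $t$, let $F_j$ be the metric on this torus defined by
$$K=t\,(\zeta_1+\dots+\zeta_j)\,\beta(\mu).$$

The metrics $F_j$ and $F_{j-1}$ differ only in a unit disc. Multiply both perturbations by a cutoff which equals 1 on the concentric disc of radius 2 and is supported in the disc of radius 3. This does not change the difference of their remainder classes. By (10), that difference is $\chi(t\int\zeta_j\beta)$.

Both $F_0$ and $F_r$ are constant norms, so their remainder classes vanish. Summing over $j$ gives $\chi(100\,t\int\beta)=0$ for all small $t$. Hence $\chi=0$.

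**Step 3.** Now let $F$ be general. Let $\rho$ be an even function of the direction, equal to 1 near the vertical and 0 near the horizontal. Put $F'=F_0+\rho\,(F-F_0)$. By Steps 1 and 2 with the axes exchanged, $\Delta(F')=0$.

The scattering maps of $F$ and $F'$ agree on nearly vertical lines, and on lines that miss the disc of radius 3. So on rightward lines they differ by an element $\psi\in\mathcal G$ close to the identity. Realize $\psi$ in a strip to the right of the disc. Together with $F'$, this gives a perturbation with the same scattering map as $F$. By Lemma 6.1,
$$\Delta(F)=\Delta(F')+e(\psi)=0.\qquad∎$$

**Corollary 6.3.** *For a closed surface $M$, the class $\operatorname{err}(M,F)$ is independent of the Finsler metric $F$.*

*Proof.* The space of Finsler metrics is convex, so it suffices to prove that the class is locally constant. Fix $F$. Each point of $M$ is the center of a coordinate disc of radius 3 on which a constant multiple of $F$ is as close as we like to a fixed constant norm. Proposition 6.2 is unaffected by multiplying all metrics by a constant. Cover $M$ by finitely many of the corresponding unit discs.

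By a partition of unity, any metric near $F$ is reached from $F$ by finitely many small changes, each supported in one of these unit discs. Consider one such change. Interpolate both metrics to the constant norm between radii 2 and 3, using the same cutoff. By additivity, the change in $\operatorname{err}(M,\cdot)$ is the difference between the values of $\Delta$ for the two resulting perturbations. Both values are zero by Proposition 6.2. ∎

### 6.3 Rescaling

*Proof of Theorem 1.1.* Put $a=\pi A$, $C=C(M,F)$ and $Z=S_{3a/4}$. For a filtered complex $Y$, let $Y^{(j)}$ be the same complex with all levels multiplied by $2^{-j}$.

By Corollary 6.3, $\operatorname{err}(M,F)=\operatorname{err}(M,F/2)$. This says that $[C]=[C^{(1)}]+[Z]$ in $\Gamma$. By Proposition 5.3, the same equation holds in the semigroup. Together with (8), it gives a constant $c$ such that
$$Y\approx_cY^{(1)}\otimes Z\qquad\text{for }Y=C\text{ and for }Y=S_a.$$

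Multiplying all levels by $2^{-j}$ multiplies the loss by $2^{-j}$. Iterating, we obtain for every $m$
$$Y\approx_{2c}Y^{(m)}\otimes Z_m,\qquad Z_m=Z^{(0)}\otimes\dots\otimes Z^{(m-1)}.$$
By Lemma 2.2,
$$|w_p(Y)-w_p(Z_m)|\le2c+2^{-m}w_p(Y).$$

Now $w_p(S_a)=\sqrt{ap}$, while $w_p(C)=\omega_p(M,F)<\infty$ by Proposition 4.6(a). Combine the inequalities for the two choices of $Y$, and let $m\to\infty$ with $p$ fixed. This gives
$$\big|\,\omega_p(M,F)-\sqrt{\pi Ap}\,\big|\le4c.\qquad∎$$

## 7 Concluding remarks

### 7.1 The constant

We used Banyaga's theorem in its qualitative form, so the proof gives no explicit value for $C(M,F)$. It would be useful to bound it in terms of finitely many derivatives of the metric.

### 7.2 A second term

Hutchings [11] conjectured that the remainder for ECH capacities is generically governed by the Ruelle invariant. The corresponding quantity for a surface is the mean rate at which conjugate points occur along geodesics. One may ask whether it determines the average of $\omega_p-\sqrt{\pi Ap}$. Our equivalence relation discards bounded errors and so does not address this question.

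### 7.3 Boundaries and higher dimensions

Theorem 1.1 concerns closed surfaces only. Corollary 6.3 does not allow the metric to change along a boundary. In higher dimensions we know of no substitute for the triangle move.
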